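# Irreducible hyperfinite subfactors of every index at least 1000

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R$ be the hyperfinite II$_1$ factor. Jones [J] realized every number in $\{4\cos^2(\pi/n):n\ge3\}\cup[4,\infty)$ as the index of a subfactor of $R$, but his examples above $4$ are reducible. He asked which indices occur for *irreducible* subfactors of $R$. See [P4] for a recent account of the problem.

Without hyperfiniteness, every index above $4$ occurs, by Popa [P1]. Inside $R$, the known values come from finite depth subfactors and commuting squares [GHJ, W, Sc]. They include $9/2$ (Bisch [B]) and $16/3,\ 25/4,\ 36/5,\ 64/7$ (Stojanovic [St]). Hyperfinite examples with Temperley–Lieb–Jones standard invariant were recently obtained at various special indices [BC, K, NP]. To my knowledge, all previously known values are algebraic, and it was open whether there are uncountably many.

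**Theorem A.** *Every real number $\ge1000$ is the index of an irreducible subfactor of $R$. The subfactor can be chosen with Temperley–Lieb–Jones standard invariant, that is, with principal graph $A_\infty$.*

This settles Jones's problem outside a bounded interval. The constant is not optimized, and the interval $(4,1000)$ is not treated.

The starting point is Popa's paper [P3]. It shows that any separable algebra can be made asymptotically orthogonal to a subalgebra of uniformly infinite index, and asks (§§3.3–3.4) which finite-dimensional algebras can be orthogonalized in finite index. Cáceres [C] solved the case of one projection. We treat the corresponding asymptotic problem for commuting squares over trees.

The main step, Theorem B, is a continuity principle: for a fixed tree, if one admissible choice of traces can be realized, then all can. We change the traces by infinitesimal surgery and control the error by Gronwall's inequality (§§3–5). A splitting lemma lets us enlarge the tree (§6), until its norm reaches the square root of the index (§7). An irreducible subfactor and a hyperfinite inclusion with atomic centres then approximate each other, and a Baire argument finishes the proof (§8).

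## 2. Setting

Fix $\delta=q+q^{-1}$ with $0<q\le1/4$. The index will be $\delta^2$. Put $d_{-1}=0$, $d_0=1$ and $d_{k+1}=\delta d_k-d_{k-1}$. Then $d_k\le qd_{k+1}$ and $d_k\asymp q^{-k}$.

### Temperley–Lieb modules

A *TL-module* is a W\*-category $\mathcal M$, closed under finite sums and subobjects, with the following data:

- finite faithful normal traces $\operatorname{Tr}$ on its endomorphism algebras, with $\operatorname{Tr}(ab)=\operatorname{Tr}(ba)$ whenever both products are defined;
- a normal \*-functor $K\mapsto KX$, $a\mapsto a\otimes1$;
- natural morphisms $c_K:K\to KXX$ with $c_K^*c_K=\delta$ and $(c_K^*\otimes1)c_{KX}=1$.

For $a\in\operatorname{End}(KX)$ put $E(a)=\delta^{-1}c_K^*(a\otimes1)c_K$. We require $\operatorname{Tr}a=\delta\operatorname{Tr}E(a)$, so $E$ is the trace-preserving expectation onto $\operatorname{End}(K)$ for the normalized traces.

Temperley–Lieb diagrams act as morphisms $KX^k\to KX^l$. Let $P_k$ be the Jones–Wenzl projection and $KX_k$ its range. Writing $\operatorname{Tr}K=\operatorname{Tr}1_K$, we have $\operatorname{Tr}(KX_k)=d_k\operatorname{Tr}K$.

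The *rotation* of $a:K'\to KX$ is $a^\circ=(a^*\otimes1)c_K:K\to K'X$. It satisfies
$$a^{\circ\circ}=a,\qquad (a^{\circ})^*a^\circ=\delta E(aa^*),\qquad \|a^\circ\|_2=\|a\|_2. \tag{2.1}$$

Call $\mathcal M$ *outer* if, for every $K\ne0$, the algebra $\operatorname{End}(K)$ is a II$_1$ factor and every morphism $KX^k\to KX^l$ commuting with it is a Temperley–Lieb morphism. By Morita equivalence it suffices to check the second condition for one $K$. Concretely, $\mathcal M$ consists of the finite modules over a II$_1$ factor, and $X$ is a self-dual bimodule. The tracial ultrapower $\mathcal M^\omega$ is again outer, because relative commutants commute with ultrapowers.

### Realizations of graphs

A *weighted graph* is a simple graph with positive weights satisfying $\sum_{w\sim v}\mu_w=\delta\mu_v$. Adjacent weights then have ratio in $[\delta^{-1},\delta]$, and degrees are bounded.

A *realization* in $\mathcal M$ consists of objects $H_v$ with $\operatorname{Tr}H_v=\mu_v$ and unitaries
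$$u_v=(u_{vw})_{w\sim v}:\bigoplus_{w\sim v}H_w\to H_vX,\qquad u_{vw}=\sqrt{\mu_w/\mu_v}\;u_{wv}^\circ. \tag{2.2}$$
The projections $u_{vw}u_{vw}^*$ form a partition of unity orthogonal to $\operatorname{End}(H_v)$ in the sense of [P3].

Let $T$ be a tree with adjacency matrix $A$. Form $\hat T$ by attaching a ray $v=v_0,v_1,v_2,\dots$ at each $v\in T$, and put $|v_j|=j$. A function $\mu$ on $T$ extends uniquely to a $\delta$-eigenfunction on $\hat T$:
$$\mu_{v_j}=d_j\mu_v-d_{j-1}(A\mu)_v. \tag{2.3}$$

For finite $T$, call $\mu$ *admissible* if $\mu>0$ and $A\mu<q^{-1}\mu$ at every vertex of $T$. In that case
$$q\|A\|<1,\qquad \mu_x\asymp q^{-|x|},\qquad 1>q\mu_{v_{j-1}}/\mu_{v_j}\longrightarrow q^2. \tag{2.4}$$
We call $\mu$ *realizable* if $(\hat T,\mu)$ has a realization.

**Theorem B.** *Let $\mathcal M$ be an ultrapower of an outer TL-module, and let $T$ be a finite tree. If one admissible weight on $T$ is realizable in $\mathcal M$, then every admissible weight is.*

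In §§3–7, $\mathcal M$ denotes such an ultrapower.

## 3. Infinitesimal perturbations

Fix an object $H\neq0$. Let $L_k(K)=\operatorname{Hom}(HX_k,K)$, with inner product
$$\langle\zeta,\zeta'\rangle=\operatorname{Tr}(\zeta^*\zeta')/\operatorname{Tr}(HX_k),$$
and let $L_{-1}=0$. We call $k$ the *level*. Morphisms act on these spaces by composition.

Let $i_k^-:X_k\to X_{k-1}X$ be the inclusion, and let $i_k^+=\sqrt{d_k/d_{k+1}}\,(i_{k+1}^-)^\circ$. The maps $\zeta\mapsto(\zeta\otimes1)i_k^\pm$ give the isometric Frobenius decomposition
$$L_k(KX)=L_{k+1}(K)\oplus L_{k-1}(K).$$
Superscripts $+$ and $-$ denote the corresponding components. The definition of $i_k^+$ gives
$$\sqrt{d_{k+1}}\,(a^\circ)^-_{k+1}=\sqrt{d_k}\,(a_k^+)^*\qquad(a:K'\to KX). \tag{3.1}$$
Since $E(i_k^\pm i_k^{\pm*})=d_k/(\delta d_{k\pm1})$ and $E(i_k^+i_k^{-*})=0$, we also have
$$E(a)_k=\frac{d_{k+1}a_{k+1}^{--}+d_{k-1}a_{k-1}^{++}}{\delta d_k}\qquad(a\in\operatorname{End}(KX)). \tag{3.2}$$

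A *finite operator* $S:K'\to K$ is a finite sum of operators $|\zeta\rangle\langle\zeta'|$, where $\zeta\in L_k(K)$ and $\zeta'\in L_k(K')$ for various $k$. Define $S^\circ$ by (3.1) and $S^{\circ\circ}=S$, and define $E(S)$ by (3.2). Put $\operatorname{Tr}S=\sum_kd_k\operatorname{tr}S_k$.

Throughout, $\operatorname{tr}$, $|\cdot|_1$ and $|\cdot|_2$ denote the ordinary trace and Schatten norms at one level. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\operatorname{Tr}$.

We use Popa's **local quantization principle** [P2, Appendix A.1]. If $N\subset M$ are II$_1$ factors, $\mathcal Y\subset M$ is finite and $\eta>0$, then some nonzero projection $p\in N$ satisfies
$$\|pyp-E_{N'\cap M}(y)p\|_2\le\eta\|p\|_2\qquad(y\in\mathcal Y).$$
Including powers of a Haar unitary of $N$ in $\mathcal Y$ makes the trace of $p$ as small as we like.

For a projection $p\in\operatorname{End}(H)$, define $S^p$ linearly by $(|\zeta\rangle\langle\zeta'|)^p=\zeta(p\otimes1)\zeta'^*$.

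**Lemma 3.1 (transfer).** *Fix finitely many morphisms $a$ and finite operators $S$. There is a sequence of nonzero projections $p$, with $\varepsilon=\operatorname{Tr}p\to0$, along which the following hold.*

1. *The map $a+S\mapsto a+S^p$ respects adjoints, rotation, $E$, and multiplication by morphisms. It respects products up to $o(\varepsilon)$ in $\|\cdot\|_1$.*
2. *$\operatorname{Tr}S^p=\varepsilon\operatorname{Tr}S+o(\varepsilon)$.*
3. *If $a$ is a partial isometry and $a+S$ is a contraction (respectively a projection), then $a+S^p$ is within $o(\varepsilon)$ in $\|\cdot\|_1$ of a contraction (respectively a projection).*

*Proof.* The exact assertions follow from the formulas for $i_k^\pm$ above.

Apply local quantization to $\operatorname{End}(H)\subset\operatorname{End}(\bigoplus_{k\le n}HX_k)$ for a large $n$. By outerness, the expectation of $\zeta^*\zeta'$ onto the relative commutant is $\langle\zeta,\zeta'\rangle1_{HX_k}$ if both vectors have level $k$, and zero if their levels differ. The errors are $o(\sqrt\varepsilon)$ in $\|\cdot\|_2$ and have supports of trace $O(\varepsilon)$. So they are $o(\varepsilon)$ in $\|\cdot\|_1$. This proves (1) and (2).

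For (3), the projection case follows from (1) by functional calculus. In the contraction case, $1-(a+S)^*(a+S)$ is a positive finite perturbation of the projection $1-a^*a$, and so is its square root. Transferring this square root gives $\operatorname{Tr}(|a+S^p|^2-1)_+=o(\varepsilon)$. Now truncate the singular values at $1$. ∎

## 4. Two asymptotically equivalent path spaces

Fix an admissible weight on a finite tree $T$. Temperley–Lieb diagrams act on paths in $\hat T$ in the usual way [GHJ]: a cup at $v$ inserts $\sum_{w\sim v}\sqrt{\mu_w/\mu_v}\,(v,w,v)$.

Let $F^o_{x,k}$ be the range of $P_k$ on the Hilbert space of paths of length $k$ from $o$ to $x$. These are Ocneanu's essential paths. Let $r_{vw}:F^o_{w,k}\to F^o_{v,k+1}$ append $v$ and apply $P_{k+1}$. With $\mathsf E_j$ the cup-cap diagrams, Wenzl's recursion reads
$$P_k\otimes1=P_{k+1}+\frac{d_{k-1}}{d_k}(P_k\otimes1)\mathsf E_k(P_k\otimes1).$$
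It shows that the following operator is unitary:
$$U_{v,k}:\bigoplus_{w\sim v}F^o_{w,k}\to F^o_{v,k+1}\oplus F^o_{v,k-1},\qquad U_{vw}^+=r_{vw},\quad U_{vw}^-=\gamma\,r_{wv}^*,\quad \gamma^2=\frac{d_{k-1}\mu_w}{d_k\mu_v}. \tag{4.1}$$

For $o,w\in T$, induction on $k$ using (4.1) gives
$$\dim F^o_{v_j,k}=(A^{k-j})_{ov},\qquad \dim F^{w_1}_{v_j,k}=(A^{k-j-1})_{wv}+1_{\{v=w,\ k=j-1\}}, \tag{4.2}$$
where negative powers of $A$ are read as zero.

Fix $o\in T$. Put $F=F^o$ and $F'=\bigoplus_{w\in T,\,w\sim o}F^{w_1}$, with unitaries $U$ and $U'$. Their dimensions agree when $k>|x|$. For $k\le|x|$, the only nonzero spaces are the lines $F_{o_j,j}$ and $F'_{w_j,j-1}$. Hence
$$h_x:=\sum_kd_k(\dim F'_{x,k}-\dim F_{x,k}) \tag{4.3}$$
is precisely the extension (2.3) of the function $-1_{\{o\}}$. By (2.4),
$$\sup_x\sum_k\frac{\mu_x}{d_k}\big(\dim F_{x,k}+\dim F'_{x,k}\big)<\infty. \tag{4.4}$$

Constants $C$ in §§4–5 are uniform over compact sets of admissible weights.

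**Lemma 4.1.** *There are unitaries $V:F_{x,k}\to F'_{x,k}$, for $k>|x|$, such that*
$$\|VU_{v,k}-U'_{v,k}V\|\le Cq^k\qquad(k>|v|+1).$$

The construction resembles the Julg–Valette operator [JV]. The almost-commutation it uses is familiar from [VV].

*Proof.* Let $B_{x,k}=\bigoplus_{w\in T,\,w\sim o}F^w_{x,k-1}$. Define $\ell:B\to F$ by prepending $o$ and applying $P_k$. Define $\ell':B\to F'$ by prepending $w_1$ on the summand $w$ and applying $P_k$. Both maps commute with the operators $r$.

Wenzl's recursion at the left end gives
$$\ell^*\ell\ge1-q(A\mu)_o/\mu_o>0,\qquad \ell'^*\ell'\ge1-q\max_w\mu_w/\mu_{w_1}>0.$$
By (4.2), both maps are therefore invertible when $k>|x|$.

The expanded form of Wenzl's recursion [M] is
$$P_{k+1}=(1\otimes P_k)\sum_{j=0}^k(-1)^j\frac{d_{k-j}}{d_k}\mathsf E_1\cdots\mathsf E_j.$$
Right multiplication by $P_k\otimes1$ kills the terms with $0<j<k$. Therefore
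$$\|P_{k+1}-(1\otimes P_k)(P_k\otimes1)\|\le\delta/d_k.$$
So $\ell^*$ and $\ell'^*$ commute with each $r$ up to $O(q^k)$ at level $k$. By holomorphic functional calculus, so do the unitaries $\ell|\ell|^{-1}$ and $\ell'|\ell'|^{-1}$.

Set $V=\ell'|\ell'|^{-1}(\ell|\ell|^{-1})^*$. It commutes with each $r$ up to $O(q^k)$. Being unitary, it does the same with each $r^*$. ∎

## 5. Proof of Theorem B

It suffices to prove the following claim: *if $\mu(s)=\mu(0)+sh$ is admissible for $0\le s\le s_0$ and $\mu(0)$ is realizable, then $\mu(s_0)$ is realizable.*

Indeed, the admissible weights form an open convex cone. By decreasing one coordinate at a time in small steps, we can pass from a realizable weight $\mu$ to any admissible weight below it. An arbitrary admissible $\nu$ satisfies $\nu/n\le\mu$ on $T$ for large $n$. We then take a direct sum of $n$ realizations of $\nu/n$.

### 5.1. The energy

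There are numbers $\theta_x=\theta_{|x|}$, with $\theta_{j+1}<\theta_j\le2\theta_{j+1}$ and $\theta_j=2^{-j}$ for large $j$, and a number $\kappa<1$, with the following property. For all $s$ and $w$, and all operators $(p_v)_{v\sim w}$,
$$0\le p_v\le q\mu_v/\mu_w,\quad\sum_vp_v=1\quad\Longrightarrow\quad\sum_v\theta_vp_v\le\kappa\theta_w. \tag{5.1}$$

To see this, let $|w|=j$. By (2.4), the neighbours other than the outward one carry total mass at most some $\pi_j<1$, with $\pi_j\le1/4$ for large $j$. Putting $\theta_{-1}=\theta_0$, we need
$$\pi_j\theta_{j-1}+(1-\pi_j)\theta_{j+1}\le\kappa\theta_j.$$
For large $j$ this holds with constant $7/8$. Choose the finitely many remaining $\theta_{j-1}$, in descending order of $j\ge1$, just above $\theta_j$.

A *configuration* consists of objects $H_v$ of traces $m_v>0$ and contractions $u_v:\bigoplus_{w\sim v}H_w\to H_vX$. Its *energy* is
$$\sum_{\text{edges }vw}\theta_{vw}\Delta_{vw},\qquad \theta_{vw}=\theta_v+\theta_w,\qquad \Delta_{vw}=2-\frac{2\operatorname{Re}\operatorname{Tr}(u_{vw}^*u_{wv}^\circ)}{\sqrt{m_vm_w}}\in[0,4].$$
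When $m\asymp\mu$, the energy has the following Lipschitz property.

**(L)** Changing $u_v$ by $t$ in $\|\cdot\|_1$, or adding to or removing from $H_v$ a summand of trace $t$, changes the energy by at most $C\theta_vt/\mu_v$. In the second case the morphisms are extended by zero or compressed.

Let $\mathcal E(s)$ be the infimum of the energy when $m=\mu(s)$. By (L), $\mathcal E$ is Lipschitz, and $\mathcal E(0)=0$. The infimum is attained, by the diagonal argument in an ultrapower.

We can take all $u_v$ in a minimizer to be unitary. Indeed, with the odd vertices fixed, the energy is affine in each even $u_v$ and is minimized at a unitary polar part. Do this at the even vertices and then at the odd ones. Thus $\mathcal E(s)=0$ implies that $\mu(s)$ is realizable.

We will prove
$$\liminf_{\varepsilon\downarrow0}\frac{\mathcal E(s+\varepsilon)-\mathcal E(s)}{\varepsilon}\le C\mathcal E(s). \tag{5.2}$$
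Gronwall's inequality then gives $\mathcal E\equiv0$, which is the claim.

Fix $s$ and a unitary minimizer, and write $\mu=\mu(s)$ and $\mathcal E=\mathcal E(s)$. Put
$$\hat u_{vw}=\sqrt{\mu_w/\mu_v}\,u_{wv}^\circ,\qquad D_v=u_v-\hat u_v,\qquad Y_v=u_v^*D_v\operatorname{diag}_w(\theta_{vw}/\mu_w).$$
Then $\|D_v\|\le C$ and $\|D_{vw}\|_2^2=\mu_w\Delta_{vw}$. Varying the phase of $u_{vw}$, and multiplying $u_v$ on the right by unitaries, gives
$$\operatorname{Tr}(u_{vw}^*D_{vw})=\mu_w\Delta_{vw}/2,\qquad Y_v=Y_v^*. \tag{5.3}$$

### 5.2. An approximate copy of $F$

Use §3 with $H=H_o$, and write $L_{w,k}=L_k(H_w)$. For a path $\pi$ of length $k$ from $o$ to $w$, define $a_\pi:H_oX^k\to H_w$ by
$$a_{(o)}=1,\qquad a_{\pi v}=u_{wv}^*(a_\pi\otimes1).$$
For fixed $k$, the $a_\pi^*$ are isometries with orthogonal ranges. Extend $a_\pi$ linearly and define
$$J:F_{w,k}\to L_{w,k},\qquad J\zeta=\sqrt{d_k\mu_o/\mu_w}\;a_\zeta P_k.$$
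By (3.1),
$$J|_{F_{v,k+1}}=\hat u_v^+J(U_{v,k}^+)^*. \tag{5.4}$$

Define $J^\perp$ in the same way, with $1-P_k$ in place of $P_k$ and the same normalization of the inner product. For a morphism $a:H_{w'}\to H_w$, traciality gives
$$J^*aJ+J^{\perp*}aJ^\perp=\begin{cases}\operatorname{Tr}(a)/\mu_w,&w=w',\\0,&w\ne w'.\end{cases} \tag{5.5}$$
In particular $J$ is a contraction. Set
$$t_{w,k}=\operatorname{tr}_{F_{w,k}}(1-J^*J),\qquad g_{v,k}=\sum_{w\sim v}\Delta_{vw}\dim F_{w,k},\qquad N_{v,k}=u_vJ-JU_{v,k}.$$
Applying (5.5) to the entries of $D_v^*D_v$ gives $|D_vJ|_2^2+|D_vJ^\perp|_2^2=g_{v,k}$. Applying it to the entries of $u_v^*D_v$, and using (5.3) and Cauchy–Schwarz, then gives
$$|D_vJ|_2^2\le g_{v,k},\qquad |J^*u_v^*D_vJ|_1\le g_{v,k}+C\sum_{w\sim v}\sqrt{t_{w,k}\,g_{v,k}}. \tag{5.6}$$

For an array $z$, write $\Sigma(z)=\sum_{v,k}\theta_v\dfrac{\mu_v}{d_k}z_{v,k}$.

**Lemma 5.1.** $\ \Sigma(g)+\Sigma(|N|_2^2)+\Sigma(t)\le C\mathcal E$.

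*Proof.* By (4.4), all three sums are finite and $\Sigma(g)\le C\mathcal E$.

*The sum of $|N|_2^2$.* Put $N'=u_v^*J-JU^*=-u_v^*NU^*$, so $|N'|_2=|N|_2$. Regard $NU^*$ as a $2\times2$ matrix. By (5.4), its $++$ entry is $D_v^+J(U^+)^*$. Its second row has the norm of $N^-$, and its second column has the norm of $N'|_{F_{v,k-1}}$.

By (3.1) and (4.1), the $w$-components of these last two operators are
$$\gamma\big((u_{wv}^+)^*J-Jr_{wv}^*\big)+D_{vw}^-J\qquad\text{and}\qquad\gamma\big(u_{wv}^+J-Jr_{wv}\big)-\gamma D_{wv}^+J.$$
The bracketed terms are blocks of $N'_{w,k-1}$ and $N_{w,k-1}$, and different $v$ give different blocks. Moreover
$$\theta_v\frac{\mu_v}{d_k}\gamma^2\le2q^2\,\theta_w\frac{\mu_w}{d_{k-1}}.$$
Summing gives $\Sigma(|N|_2^2)\le8q^2\Sigma(|N|_2^2)+C\Sigma(g)$. Since $8q^2\le1/2$, we get $\Sigma(|N|_2^2)\le C\mathcal E$.

*The sum of $t$.* By (5.4),
$$t_{v,k+1}=\dim F_{v,k+1}-|\hat u_vJ(U^+)^*|_2^2+|\hat u_v^-J(U^+)^*|_2^2.$$
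Here $\hat u_v^-J(U^+)^*=(N^--D_v^-J)(U^+)^*$ and $\hat u_v^*\hat u_v=1-u_v^*D_v-D_v^*u_v+D_v^*D_v$. Thus (5.6) yields
$$t_{v,k+1}\le\sum_{w\sim v}\operatorname{tr}\big(r_{vw}^*r_{vw}(1-J^*J)\big)+C\Big(g_{v,k}+|N_{v,k}|_2^2+\sum_{w\sim v}\sqrt{t_{w,k}g_{v,k}}\Big).$$
The operators $p_v=\frac{d_k\mu_v}{d_{k+1}\mu_w}r_{vw}^*r_{vw}$ on $F_{w,k}$ sum to $1$, by unitarity of $U_{w,k+1}$. Since $\|r_{vw}\|\le1$, they satisfy the hypothesis of (5.1). As $t_{w,0}=0$, we obtain
$$\Sigma(t)\le\kappa\Sigma(t)+C\mathcal E+C\sqrt{\Sigma(t)\mathcal E}.$$
Hence $\Sigma(t)\le C\mathcal E$. ∎

Write $J=I|J|$, with $I:F_{w,k}\to L_{w,k}$ an isometry. Then $|I-J|_2^2\le|I-J|_1\le t_{w,k}$. From now on identify $F$ with $IF$, and let $\Pi$ be the projection onto it.

Let $z_{v,k}$ be the sum of $g+|N|_2^2+t$ over all $(v',k')$ with $\operatorname{dist}(v,v')\le1$ and $|k-k'|\le1$. Put $\tilde N=u_v\Pi-U_{v,k}$. Lemma 5.1 and (5.6) give $\Sigma(z)\le C\mathcal E$ and, at $(v,k)$,
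$$|\tilde N|_2^2\le Cz,\qquad \|Y_v\|\le C\frac{\theta_v}{\mu_v},\qquad |Y_v\Pi|_2\le C\frac{\theta_v}{\mu_v}\sqrt z,\qquad|\Pi Y_v\Pi|_1\le C\frac{\theta_v}{\mu_v}z. \tag{5.7}$$
Note also that $|u_v^*\Pi-U^*|_2=|\tilde N|_2$.

### 5.3. Replacing $F$ by $F'$

For $k>|x|$, identify $F'_{x,k}$ with $F_{x,k}$ by Lemma 4.1. For $k\le|x|$, place $F'_{x,k}$ in the second summand of $L_k(H_x\oplus H)$. Set $L'=(L\ominus F)\oplus F'$, and extend all operators by zero.

Define contractions $u'_{v,k}:\bigoplus_wL'_{w,k}\to L'_{v,k+1}\oplus L'_{v,k-1}$ by
$$u'=\begin{cases}uG,\quad\text{where }G=U^*U'+1-\Pi,& k>|v|+1,\\ U'+(1-\Pi)u(1-\Pi),&k\le|v|+1.\end{cases}$$
Put $S=u'-u$, $Z=S-(U'-U)$ and $\sigma=\mu_v/d_k$. We claim that $\|U'-U\|\le C\sigma$ and
$$|Z|_2^2+\operatorname{tr}(1_{L'}-u'^*u')+\frac{\mu_v}{\theta_v}\big|\operatorname{Re}\operatorname{tr}(Yu^*S)\big|\le C\sigma^2z_{v,k}. \tag{5.8}$$

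*Case $k>|v|+1$.* Lemma 4.1 gives $\|G-1\|=\|U'-U\|\le Cq^k\le C\sigma$. The operator $u'$ is unitary, and $Z=\tilde NU^*(U'-U)$. Since $Y$ is self-adjoint and $G$ is unitary,
$$\operatorname{Re}\operatorname{tr}(Yu^*S)=-\tfrac12\operatorname{tr}\big(\Pi Y\Pi\,(G-1)^*(G-1)\big).$$
So (5.7) proves (5.8).

*Case $k\le|v|+1$.* If $k<|v|-2$, all the relevant spaces $F,F'$ vanish and $S=0$. Otherwise $\sigma\asymp1$. We have
$$Z=-\tilde N-\Pi u(1-\Pi),\qquad\operatorname{tr}(1_{L'}-u'^*u')=|\Pi u(1-\Pi)|_2^2\le|\tilde N|_2^2.$$
Since $S=U'-u\Pi-\Pi u(1-\Pi)$,
$$|\operatorname{tr}(Yu^*S)|\le|\Pi Yu^*\Pi|_1+|\Pi Y\Pi|_1+|Yu^*\Pi|_2\,|\tilde N|_2.$$
Substitute $u^*\Pi=U^*+(u^*\Pi-U^*)$ and apply (5.7). This proves (5.8).

### 5.4. The change in energy

Fix a large $n$, and perform the replacements of spaces and operators only at levels $k\le n$. The perturbations are then finite operators, and they involve finitely many vertices.

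Lemma 3.1 gives morphisms $\tilde u_v=u_v+S_v^p$ and new objects of traces $m_x$. By (4.3), $m_x=\mu_x+\varepsilon h_x+o(\varepsilon)$ for $|x|\le n$. For all $x$, we have $|m_x-\mu_x|\le C\varepsilon\mu_x$ when $\varepsilon$ is small.

Up to $o(\varepsilon)$, the $\tilde u_v$ are contractions between the new objects, with one exception caused by the cutoff. At levels $n$ and $n+1$ we must compress their ranges, by operators of bounded rank, at the boundedly many vertices with $n\le|v|\le n+2$. There $\mu_v\asymp d_n$, so by (L) this costs at most $C\theta_n\varepsilon+o(\varepsilon)$. Correcting all traces to $\mu(s+\varepsilon)$ has the same cost. Hence
$$\mathcal E(s+\varepsilon)\le\sum\theta_{vw}\tilde\Delta_{vw}+C\theta_n\varepsilon+o(\varepsilon), \tag{5.9}$$
where $\tilde\Delta$ is computed from $\tilde u$ and $m$.

The arithmetic–geometric mean inequality gives
$$\sqrt{\frac{m_vm_w}{\mu_v\mu_w}}\,\tilde\Delta_{vw}\le\frac{\|\tilde u_{vw}-\sqrt{\mu_w/\mu_v}\,\tilde u_{wv}^\circ\|_2^2}{\mu_w}+\frac{m_w-\|\tilde u_{vw}\|_2^2}{\mu_w}+\frac{m_v-\|\tilde u_{wv}\|_2^2}{\mu_v}.$$
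Expanding by Lemma 3.1, the sum in (5.9) is at most
$$(1+C\varepsilon)\mathcal E+\varepsilon(\mathrm I+\mathrm{II}+\mathrm{III})+o(\varepsilon),$$
where
$$\mathrm I=2\sum_{v,\,k\le n}d_k\operatorname{Re}\operatorname{tr}(Y_vu_v^*S_{v,k}),\qquad \mathrm{II}=C\sum_{v,\,k\le n}\frac{\theta_vd_k}{\mu_v}\operatorname{tr}(1_{L'}-u'^*_{v,k}u'_{v,k}),$$
$$\mathrm{III}=\sum_{\text{edges }vw}\frac{\theta_{vw}}{\mu_w}\big\|S_{vw}-\sqrt{\mu_w/\mu_v}\,S_{wv}^\circ\big\|_2^2.$$

Observe that $(\theta_vd_k/\mu_v)\sigma^2=\theta_v\mu_v/d_k$. So (5.8) bounds $\mathrm I$, $\mathrm{II}$, and the contribution of $Z$ to $\mathrm{III}$, by $C\Sigma(z)\le C\mathcal E$.

By (4.1), both $U$ and $U'$ satisfy the rotation relation in (2.2) exactly. Their contribution to $\mathrm{III}$ therefore cancels, except for the $+$ components at level $n$. These contribute at most
$$C\sum_x\theta_x\frac{\mu_x}{d_n}(\dim F_{x,n}+\dim F'_{x,n}),$$
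which tends to $0$ by (4.4) and the summability of $\theta$.

The constants $C$ do not depend on $n$. Letting first $\varepsilon\to0$ along the sequence of Lemma 3.1, and then $n\to\infty$, proves (5.2). This proves Theorem B. ∎

## 6. Adding a leaf

From now on $\delta^2\ge1000$, so $q^{-2}>997$. The next proof uses the second variation of a functional also used by Cáceres [C] in the case $g=1$.

**Lemma 6.1.** *Let $g\in\operatorname{End}(KX)$ be a projection with $E(g)=2\alpha1$, where $\alpha\ge0.36$. Then some projection $f\le g$ has $E(f)=\alpha1$.*

*Proof.* Let $\tau$ be the normalized trace. Minimize $\|E(f)-\alpha\|_2$ over projections $f\le g$ with $\tau(f)=\alpha$. The minimum is attained in the ultrapower.

Put $f'=g-f$, $b=E(f)-\alpha$ and $m=\|b\|$, and suppose that $m>0$. Exchanging $f$ and $f'$ if necessary, assume that $m\in\operatorname{sp}(b)$.

For $\xi=f'\xi f$, conjugation by $e^{s(\xi-\xi^*)}$ changes $f$ by $s(\xi+\xi^*)+s^2(\xi\xi^*-\xi^*\xi)+O(s^3)$. Minimality gives $f'bf=0$ and
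$$\langle\xi,W\xi\rangle\le2\|E(\xi)\otimes1\|_2^2,\qquad\text{where }W\xi=\xi\,fbf-f'bf'\,\xi. \tag{6.1}$$

*Step 1: a spectral bound.* Take spectra in the respective corners, and put
$$\beta_+=\max\operatorname{sp}(fbf),\qquad\beta=\beta_+-\min\operatorname{sp}(f'bf').$$
Since $\tau(bf')=-\tau(b^2)\le0$, we have $\beta\ge\beta_+$.

Let $\zeta$ be the spectral projection of $b$ for $[m-\eta,m]$, normalized to a unit vector in $L^2$. As $\eta\to0$, we have $\|f\zeta\|^2\to\alpha+m$ and $\|f'\zeta\|^2\to\alpha-m$. Apply the inequality
$$\langle y,(b+m)y\rangle\ge(2m-\eta)|\langle\zeta,y\rangle|^2$$
to $y=2f\zeta+f'\zeta$. In the limit,
$$4(\alpha+m)(\beta_++m)+2m(\alpha-m)\ge2m(3\alpha+m)^2.$$
Rearranging,
$$4(\alpha+m)\beta_+\ge m\big[\alpha(18\alpha-6)+m(12\alpha-2+2m)\big]\ge0.48\,m(\alpha+m).$$
Hence
$$\beta\ge0.12\,m. \tag{6.2}$$

*Step 2: $m$ is small.* Let $\mathcal H$ be the $\|\cdot\|_2$-completion of the finite operators on $KX$. By Lemma 3.1, (6.1) holds on $f'\mathcal Hf$. By (3.2), the map $\xi\mapsto E(\xi)\otimes1$ is the orthogonal projection onto the subspace $\mathcal H_0$ of operators $y=(y_{k+1}\oplus y_{k-1})_k$.

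Choose a rank-one unit vector $\xi_0\in f'\mathcal Hf$ at level $0$, lying in the spectral subspace of $W$ for $[\beta-\eta,\beta]$. By (3.2), $\|E(\xi_0)\otimes1\|_2^2=\delta^{-2}$. Thus (6.1) gives $\beta\le2\delta^{-2}$, and (6.2) gives $m\le0.017$.

*Step 3: contradiction.* By (3.2), $f^{--}\ge E(f)-q^2\ge0.34$, and likewise $f'^{--}\ge0.34$. Split $y\in\mathcal H_0$ into its two diagonal corners $y^+$ and $y^-$. Since $d_{k-1}\le q^2d_{k+1}$, we have $\|y^+\|_2\le q\|y^-\|_2$. Therefore
$$\|f'yf\|_2\ge(0.34-q)\|y^-\|_2\ge0.3\|y\|_2.$$
It follows that the projection $\xi_1$ of $\xi_0$ onto the closed subspace $f'\mathcal H_0f$ satisfies $s:=\|\xi_1\|_2^2\le\delta^{-2}/0.09\le1/90$.

The vector $\xi=\xi_0-\xi_1$ has $E(\xi)=0$ and $\|\xi\|_2^2=\langle\xi,\xi_0\rangle=1-s$. Since $W+2m\ge0$, inequality (6.1) gives
$$0\ge\langle\xi,W\xi\rangle\ge(\beta-\eta+2m)(1-s)^2-2m(1-s).$$
Letting $\eta\to0$ gives $\beta\le2m/89$, contradicting (6.2). ∎

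Call a finite tree *good* if it has a realizable admissible weight. By Theorem B, all its admissible weights are then realizable.

**Corollary 6.2.** *The one-vertex tree is good. Suppose $T$ is good and has an admissible weight with $(A\mu)_v\le0.28\,\delta\mu_v$. Then the tree obtained by adding a leaf at $v$ is good.*

*Proof.* Realizations propagate along rays with positive weights. Indeed, suppose $u_{xy}$ is an isometry whose range projection has expectation $\mu_y/(\delta\mu_x)$. By (2.1), the morphism $u_{yx}$ prescribed by (2.2) is an isometry whose range projection has scalar expectation. The complementary projection also has scalar expectation, and it supplies the next object on the ray. This proves the first assertion.

For the second, realize $\mu$. The projection $g=u_{vv_1}u_{vv_1}^*$ has scalar expectation $2\alpha\ge0.72$. Split it by Lemma 6.1 and continue each half along its own ray. This realizes the enlarged tree, with weight $\alpha\delta\mu_v$ at the new leaf. That weight function is admissible because $\alpha\delta>q$. ∎

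## 7. A realizable graph of finite total weight

**Proposition 7.1.** *There is a weighted graph $(\Gamma,\mu)$ with $\sum_x\mu_x^2=1$, depending only on $\delta$, which has a realization in $\mathcal M^\omega$.*

*Proof.* Put $\rho=q^{-1}$ and $y_0=1$, and define recursively
$$n_j=\big\lfloor\rho^2\min(0.27,\ y_j/1.8)\big\rfloor,\qquad x_{j+1}=\rho^2y_j/n_j,\qquad y_{j+1}=1-1/x_{j+1}.$$
Inductively $x_j\ge1.8$, $y_j\ge4/9$ and $0.245\rho^2\le n_j\le0.27\rho^2$. For $j\ge1$ we have $y_j\le x_j/4$, so
$$x_{j+1}\le1.005\max(x_j/1.08,\ 1.8).$$
Thus $x_j\le1.81$ for large $j$.

Let $T$ be the rooted tree in which each vertex of depth $j$ has $n_j$ children. Give depth $j$ the weight $a_j$, where $a_{j+1}=a_jx_{j+1}/\rho$. The resulting function $\mu$ satisfies $A\mu=\rho\mu$.

The sums of $\mu^2$ over successive depths have ratio $y_jx_{j+1}$, which is eventually at most $0.81$. On $\Gamma=\hat T$, formula (2.3) gives $\mu_{v_j}=q^j\mu_v$. Hence $\mu\in\ell^2(\Gamma)$, and we normalize it.

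A finite subtree $T'$, with adjacency matrix $A'$, has $\|A'\|<\rho$. So every positive $\nu$ with $A'\nu\le\rho\nu$ is a limit of the admissible weights $\nu+\eta(\rho-A')^{-1}1$.

Add the vertices of $T$ one at a time, in order of depth. We show that all the resulting trees are good. Suppose that the next vertex is a child of a vertex $v$ of depth $j\ge1$. On the current tree define $\nu$ as follows:

- $\nu=\mu$ at depths less than $j$;
- $\nu=1.37a_{j-1}/\rho$ at depth $j$, except that $\nu_v=0.1\rho a_{j-1}$;
- at depth $j+1$, $\nu$ is the value at the parent divided by $\rho$.

Then $A'\nu\le\rho\nu$. At depth $j-1$ this follows from $1.37n_{j-1}+0.1\rho^2\le1.8n_{j-1}$. At depth $j$, away from $v$, it follows from $1/1.37+0.27<1$. At $v$,
$$(A'\nu)_v/\nu_v\le(10+n_j-1)/\rho<0.28\rho.$$
At all other vertices equality holds. So Corollary 6.2 applies to a nearby admissible weight. For $j=0$, use the value $1$ at the root and $1/\rho$ at its children.

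Thus every ball in $T$ is good. Choose admissible weights on the balls converging pointwise to $\mu$. Their extensions converge pointwise on $\Gamma$. The ultraproduct of their realizations is a realization of $(\Gamma,\mu)$. ∎

## 8. Proof of Theorem A

An object $K$ of a TL-module gives a *tower* $M_k=\operatorname{End}(KX^k)$, with normalized traces and Jones projections $e_k=\delta^{-1}\mathsf E_k\in M_{k+1}$. Embeddings of towers are required to preserve levels, traces and Jones projections.

### 8.1. The graph module

Take $(\Gamma,\mu)$ from Proposition 7.1. For a II$_1$ factor $P$, define the usual graph module $\mathcal G(P)$ (compare [DY]). Its objects are families $(K_v)$ of Hilbert $P$-modules with $\sup_v\dim_PK_v/\mu_v<\infty$, and its morphisms are bounded families of module maps. Set
$$(KX)_v=\bigoplus_{w\sim v}K_w,\qquad\operatorname{Tr}=\sum_v\mu_v\operatorname{Tr}_P.$$
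The cup has the coefficients $\sqrt{\mu_w/\mu_v}$ of §4.

Fix projections $p_v\in R$ of trace $\mu_v$. For $P=R$ or $R^\omega$, take the base object $K=(p_vL^2(P))_v$, which has trace $1$. Let $Q_\bullet$ be its tower for $P=R$. Each $Q_k$ is a direct sum of hyperfinite factors. The tower for $P=R^\omega$ is $Q_\bullet^\omega$, and $Q_\bullet\bar\otimes R\cong Q_\bullet$.

### 8.2. An outer submodule of $\mathcal G(R^\omega)$

We use the construction of Guionnet, Jones and Shlyakhtenko [GJS]. For each $i\ge1$ and each edge, take elements $y^i_{wv}=(y^i_{vw})^*\in p_wR^\omega p_v$ arising as limits of independent rectangular Gaussian matrices, with $\tau(|y^i_{wv}|^2)=\mu_v\mu_w$. Their moments are given by the non-crossing Wick formula, and families with different $i$ are free over the vertex algebra [Sh, GJS].

Let $s_i:K\to KX$ have entries $\mu_v^{-1/2}y^i_{wv}$ at $v$. Then $s_i^\circ=s_i$. Let $\mathcal F$ be the TL-submodule generated by $K$ and the $s_i$.

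**Lemma 8.1.** *$\mathcal F$ is outer.*

*Proof.* Morphisms $KX^k\to KX^l$ are matrices indexed by pairs of paths, with entries in spaces $p_wR^\omega p_{w'}$. Let $\Phi$ replace such an entry $x$ by $\mu_w^{-1}\tau(x)p_w$ if $w=w'$, and by $0$ otherwise. This map is bimodular over Temperley–Lieb morphisms.

By naturality and the identity $s_i^*=c_K^*(s_i\otimes1)$, every word $a$ in the generators is a diagram composed with a product of morphisms $s_i\otimes1$. We have $\Phi((s_i\otimes1)s_i)=c_K$. The Wick formula therefore expresses $\Phi(a)$ as a sum of Temperley–Lieb diagrams.

At every vertex, $s_i^*s_i$ has the free Poisson law of rate $\delta>1$, which has no atoms. So some unitary $w_i\in W^*(s_i^*s_i)$ has $\Phi(w_i)=0$. By freeness, the conjugates of $a-\Phi(a)$ by the $w_i$ are pairwise orthogonal, for those $i$ not occurring in $a$. Thus averages of conjugates of $a$ converge to $\Phi(a)$.

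It follows that only Temperley–Lieb morphisms in $\mathcal F$ commute with $\operatorname{End}_{\mathcal F}(K)$. In particular, the endomorphism algebras of $K$ and $KX$ are II$_1$ factors. They are linked by $s_1\ne0$, so every object of $\mathcal F$ is a summand of a multiple of $K$. Hence $\mathcal F$ is outer. ∎

### 8.3. Mutual approximation

By Proposition 7.1, the module $\mathcal N=(\mathcal F^\omega)^\omega$ contains a realization $(H_v,u_v)$ of $(\Gamma,\mu)$. Let $B_\bullet$ be the tower of the outer module $\mathcal N\bar\otimes R$ at the base object. Consider the functor
$$\mathcal G(R)\to\mathcal N\bar\otimes R,\qquad(K_v)\longmapsto\bigoplus_vH_v\otimes K_v.$$
It preserves traces. The unitaries $u_v$ make it commute with $X$, and (2.2) says exactly that it preserves the cup. It sends $K$ to an object of trace $1$, which is isomorphic to the base object by factoriality. Therefore $Q_\bullet$ embeds in $B_\bullet$.

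Conversely, $B_\bullet$ is obtained from $Q_\bullet$ by taking ultrapowers, passing to a subtower, and tensoring with $R$. So every finite set of moments in $B_\bullet$ can be approximated in $Q_\bullet$.

### 8.4. The generic limit

Consider the joint \*-distributions of the Jones projections and a family of contractions $a_{k,i}\in Q_k$, where $k\ge0$ and $i\ge1$. Let $\mathcal L$ be their closure in the topology of convergence of moments. It is compact and metrizable. By §8.3, the distributions coming from $B_\bullet$ also form a dense subset of $\mathcal L$.

Each point of $\mathcal L$ gives, by the GNS construction, tracial von Neumann algebras
$$N_k=W^*\big(a_{j,i}\ (j\le k),\ e_1,\dots,e_{k-1}\big).$$
The projection $e_k$ commutes with $N_{k-1}$, and $\tau(xe_k)=\delta^{-2}\tau(x)$ for $x\in N_k$.

Fix $k$, a rational $\eta>0$, and a finite set of \*-polynomials $x$ in the generators of $N_k$ with coefficients in $\mathbb Q[i]$. Consider the following conditions, with distances measured in $\|\cdot\|_2$.

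1. Some finite-dimensional subalgebra of $N_k$ is at distance less than $\eta$ from every $x$.
2. Each $x$ has a convex combination of $\mathcal U(N_0)$-conjugates at distance less than $\eta$ from $\operatorname{Alg}(1,e_1,\dots,e_{k-1})$.
3. If $k\ge1$, each $e_kxe_k$ is at distance less than $\eta$ from $N_{k-1}e_k$.
4. If $k\ge2$, each $x$ is at distance less than $\eta$ from $\operatorname{span}N_{k-1}e_{k-1}N_{k-1}$.

Each condition is open. By Kaplansky density, its witnesses can be approximated by polynomials with uniformly bounded norms. Bounded approximate unitaries and approximate matrix units in a finite von Neumann algebra are close to exact ones.

Each condition is also dense. A basic open set constrains only finitely many of the variables. Choose in it a distribution from $Q_\bullet$ for (1), or from $B_\bullet$ for (2)–(4). Witnesses exist there, because $Q_k$ is hyperfinite and $B_\bullet$ is the Jones tower of an outer module. Assign those witnesses, rescaled if necessary, to unconstrained variables.

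By Baire's theorem, some point of $\mathcal L$ satisfies all these countably many conditions. For that point, (1) makes every $N_k$ hyperfinite, and (2) gives
$$N_0'\cap N_k=\operatorname{Alg}(1,e_1,\dots,e_{k-1}).$$
In particular $N_0'\cap N_1=\mathbb C$, so $N_0\subset N_1$ is an irreducible inclusion of factors.

By (3) and the trace identity, $e_kxe_k=E_{N_{k-1}}(x)e_k$ for $x\in N_k$. Together with (4), this identifies $N_{k+1}$ with the basic construction of $N_{k-1}\subset N_k$. Hence $N_\bullet$ is the Jones tower of $N_0\subset N_1$, and
$$[N_1:N_0]=\tau(e_1)^{-1}=\delta^2.$$

A proper irreducible inclusion of finite factors is of type II$_1$, so $N_0\cong N_1\cong R$. Its higher relative commutants are the Temperley–Lieb algebras, as computed above. Since $\delta^2\ge1000$ was arbitrary, Theorem A follows. ∎

## References

[B] D. Bisch, *An example of an irreducible subfactor of the hyperfinite II₁ factor with rational, noninteger index*, J. Reine Angew. Math. 455 (1994).

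[BC] D. Bisch, J. Cáceres, *New hyperfinite subfactors with infinite depth*, preprint (2025).

[C] J. Cáceres, *The relative dimension set of an extremal subfactor of finite index*, arXiv:2611.02336.

[DY] K. De Commer, M. Yamashita, *Tannaka–Kreĭn duality for compact quantum homogeneous spaces II*, J. Reine Angew. Math. 708 (2015).

[GHJ] F. Goodman, P. de la Harpe, V. Jones, *Coxeter Graphs and Towers of Algebras*, Springer, 1989.

[GJS] A. Guionnet, V. Jones, D. Shlyakhtenko, *Random matrices, free probability, planar algebras and subfactors*, Clay Math. Proc. 11 (2010).

[J] V. Jones, *Index for subfactors*, Invent. Math. 72 (1983).

[JV] P. Julg, A. Valette, *K-theoretic amenability for SL₂(ℚₚ), and the action on the associated tree*, J. Funct. Anal. 58 (1984).

[K] K. Kitamura, *Classifiable C\*-algebras have quantum symmetries*, arXiv:2609.16999.

[M] S. Morrison, *A formula for the Jones–Wenzl projections*, arXiv:1503.00384.

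[NP] R. Nicoară, S. Popa, *Rigidity phenomena for weighted graphs of commuting-square subfactors*, arXiv:2612.02129.

[P1] S. Popa, *Markov traces on universal Jones algebras and subfactors of finite index*, Invent. Math. 111 (1993).

[P2] S. Popa, *Classification of amenable subfactors of type II*, Acta Math. 172 (1994).

[P3] S. Popa, *Asymptotic orthogonalization of subalgebras in II₁ factors*, arXiv:1707.07317.

[P4] S. Popa, *W\*-representations of subfactors and restrictions on the Jones index*, Enseign. Math. 69 (2023).

[Sc] J. Schou, *Commuting squares and index for subfactors*, thesis (1990), arXiv:1304.5907.

[Sh] D. Shlyakhtenko, *Random Gaussian band matrices and freeness with amalgamation*, Int. Math. Res. Not. (1996).

[St] H. Stojanovic, *New examples of irreducible subfactors of the hyperfinite II₁ factor with rational, non-integer index*, thesis, Vanderbilt University (2021).

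[VV] S. Vaes, R. Vergnioux, *The boundary of universal discrete quantum groups, exactness, and factoriality*, Duke Math. J. 140 (2007).

[W] H. Wenzl, *Hecke algebras of type Aₙ and subfactors*, Invent. Math. 92 (1988).
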